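\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\vis}{\beta^{\mathrm{vis}}}
\newcommand{\hid}{\beta^{\mathrm{hid}}}

\title{Optimal Efficient Estimation in Sparse Generalized Linear Models:\\ State Evolution and Hypergraph Planted Clique}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
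Approximate message passing is widely conjectured to be the best polynomial-time method for noisy generalized linear models. We prove that its state evolution is the limit of efficient estimation for signals of sublinear sparsity, assuming the partite hypergraph planted clique conjecture of Brennan and Bresler. The signal has about $k=d^{\theta}$ nonzero entries, for any $\theta\in(0,1)$, and there are $n\sim\alpha k\log(d/k)$ samples. For all but countably many $\alpha$, the smallest squared error that an efficient estimator can reach is the largest fixed point of a scalar recursion. This holds for Gaussian designs with an arbitrary link, and for linear regression with orthogonally invariant designs of arbitrary well-conditioned spectrum. In particular, binary sparse regression with Gaussian design and noise variance $\sigma^2$ has computational threshold exactly $2(1+\sigma^2)k\log(d/k)$. The hypothesis concerns only an exponent, yet the conclusion is sharp in the constant.
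\end{abstract}

\section{Introduction}

In a generalized linear model (GLM), one observes a design $X\in\R^{n\times d}$ with rows $x_i$, and responses $y_i$ that depend on an unknown vector $\beta$ through $\ip{x_i}{\beta}$. For random designs, the best known efficient estimators of $\beta$ are variants of approximate message passing (AMP). Their error is a fixed point of a recursion called state evolution. This error is often much larger than the Bayes risk, and the gap is conjectured to be unavoidable in polynomial time \cite{BKM,MLKZ}.

Zhang, Ji, Venkataramanan and Mondelli \cite{ZJVM} recently analyzed such an algorithm, Bayes-GVAMP, for orthogonally invariant designs. They close by asking when and why it is computationally optimal. Some condition is needed, because lattice reduction can beat AMP when the noise is absent or exponentially small \cite{ZG,SZB}.

A central instance of the question is sparse linear regression. With $k\ll d$ nonzero coefficients and small noise, $\ell_1$ minimization and AMP need about $2k\log(d/k)$ Gaussian measurements \cite{DT,Tak24}. Exhaustive search needs far fewer \cite{GZ,RXZ}. Gamarnik and Zadik \cite{GZ} conjectured that the intermediate range is computationally hard. The published evidence concerns restricted classes of algorithms. Reductions cover all efficient algorithms, but those starting from planted clique typically lose logarithmic factors, which is more than the entire gap here.

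\paragraph{Contributions.} We answer the question for sublinear sparsity, under an existing planted clique hypothesis (Conjecture \ref{conj}).
\begin{enumerate}
\item No polynomial-size circuit has error below the state evolution fixed point (Theorem \ref{thm:lower}). For Gaussian designs the link is arbitrary. For the linear link the design may be orthogonally invariant.
\item An explicit iteration attains this fixed point under the same assumptions (Theorem \ref{thm:upper}). The optimal efficient error is therefore known exactly.
\item The gap conjectured by Gamarnik and Zadik follows, with the sharp constant and at every polynomial sparsity (Corollary \ref{cor:GZ}).
\end{enumerate}
The main new tool is a reduction that removes almost all the variance of a wide Gaussian matrix along a hidden sparse direction and replaces it by a prescribed distribution (Theorem \ref{thm:core}). The regime of fixed $n/d$ studied in \cite{ZJVM} is not covered; see Section \ref{sec:discussion}.

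\section{Related work}

\paragraph{Approximate message passing.}
Takeuchi derived state evolution at sublinear sparsity for Gaussian \cite{Tak24} and orthogonally invariant \cite{Tak25} designs. Theorem \ref{thm:upper} is a variant of those results, and its algorithm resembles the successive decoder of Joseph and Barron \cite{JB}. We include a short proof so that both bounds hold under identical assumptions. The new result is the lower bound.

\paragraph{Restricted algorithms.}
AMP is optimal among first-order methods \cite{CMW}, and among low-degree polynomials in spiked matrix models \cite{FJSW}. For sparse regression there is an overlap gap property \cite{GZ}, and there are low-degree lower bounds for detection \cite{BEH,AV}. The bound of \cite{BEH} approaches the constant $2$ as $\theta\to0$.

\paragraph{Reductions.}
Planted clique reductions for sparse estimation go back to Berthet and Rigollet \cite{BR}. The closest work is that of Brennan and Bresler \cite{BB}. They introduced our hypothesis and applied it to negatively spiked sparse PCA and to mixed and robust regression, with signal strength tending to zero. Other hardness results for sparse regression use worst-case or correlated designs, or sample sizes at which $\beta$ is not identifiable \cite{ZWJ,KKMR,BDT,GVV}. We know of no published reduction that yields the exact AMP error from a planted clique hypothesis. We borrow the Bernoulli-to-Gaussian kernel and Gaussian cloning from \cite{MW,BBH}. Amplification of small advantages for planted clique appears in \cite{HS}, and our alternating conditioning is modeled on Bolthausen's \cite{Bol}.

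\section{Preliminaries}

\subsection{Notation and definitions}

Limits are taken as $d\to\infty$, and $\|\cdot\|$ is the Euclidean or operator norm. We write $A\lesssim B$ if $A\le d^{o(1)}B$, uniformly over any indices involved. An event is \emph{overwhelming} if its probability is $1-d^{-\omega(1)}$. A sequence is \emph{noticeable} if it is at least $d^{-o(1)}$ along a subsequence. We pass to subsequences without comment. The symbols $G,G',G_1,g,g'$ denote independent standard Gaussian arrays.

An algorithm is \emph{efficient} if it is a Boolean circuit of size $\mathrm{poly}(d)$ that reads each real input to $\mathrm{poly}(d)$ bits. It may also use an independent random input of polynomial length with an arbitrary law. This adds no distinguishing power, since that input can be fixed to its best value. We describe reductions over the reals. They use only linear algebra and sampling, and each number passed to an estimator is either fixed or has a polynomially bounded density. Working to polynomially many bits therefore changes all probabilities by $d^{-\omega(1)}$.

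\subsection{Model}

The responses are
\[
y_i=q\big(\ip{x_i}{\beta}+\sigma_d\varepsilon_i,\ \varepsilon_i'\big),\qquad 1\le i\le n .
\]
Here $q:\R^2\to\R$ is a fixed Borel function, the $\varepsilon_i$ are i.i.d.\ $\cN(0,1)$, and the $\varepsilon_i'$ are i.i.d.\ with a fixed law. The objects $X,\beta,\varepsilon,\varepsilon'$ are independent.
\begin{enumerate}[label=(A\arabic*)]
\item $\log k/\log d\to\theta\in(0,1)$ and $n/(k\log(d/k))\to\alpha\in(0,\infty)$.
\item The entries of $\beta$ are i.i.d. Each is distributed as $\mathsf U/\sqrt k$ with probability $k/d$ and is zero otherwise. The variable $\mathsf U\ne0$ is bounded and $\E\mathsf U^2=1$.
\item $\sigma_d\to\sigma\in[0,\infty)$ and $\sigma_d\ge d^{-o(1)}$.
\item One of the following holds.
\begin{itemize}
\item[(G)] The entries of $X$ are i.i.d.\ $\cN(0,1)$.
\item[(O)] The link is $q(z,\varepsilon')=z$, and $X=\sqrt d\,O\Lambda H^\top$. Here $H\in\R^{d\times n}$ is Haar distributed with orthonormal columns, $O$ is orthogonal, and $\Lambda=\mathrm{diag}(\lambda_i)$. The $\lambda_i$ lie in a fixed compact subset of $(0,\infty)$, and their empirical law converges to that of $\mathsf\Lambda$.
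\end{itemize}
\end{enumerate}
We treat $(O,\Lambda)$ as deterministic. Random choices independent of $H$, such as a Haar $O$, are covered by conditioning.

\subsection{Hardness assumption}

Take $\kappa M$ vertices, divided into $\kappa$ known parts of size $M$. Under the null law, each set of $s$ vertices is a hyperedge independently with probability $1/2$. Under the planted law, one also picks a uniform vertex $\pi_l\in[M]$ in each part $l$ and adds all hyperedges among these $\kappa$ vertices.

\begin{conjecture}[Partite hypergraph planted clique \cite{BB}]\label{conj}
Fix $s\ge3$ and $\epsilon>0$, and let $\kappa^{1+\epsilon}\le M\le\mathrm{poly}(\kappa)$. Every family of circuits of size $\mathrm{poly}(\kappa)$ distinguishes the two laws with advantage at most $1/2$ for all large $\kappa$.
\end{conjecture}

This is the $k$-\textsc{hpc}$^s$ conjecture of \cite{BB}, stated for circuits. We need it only for cliques polynomially smaller than the square root of the number of vertices.

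\section{Main results}

\subsection{State evolution and an efficient estimator}

For $v\in(0,1]$, let $\mathsf P\sim\cN(0,1-v)$ and $\mathsf W\sim\cN(0,1)$ be independent, and put $\mathsf Y=q(\mathsf P+\sqrt{v+\sigma^2}\,\mathsf W,\varepsilon_1')$. Define
\begin{equation}\label{eq:J}
J(v)=\frac{\E\big[\E[\mathsf W\mid \mathsf P,\mathsf Y]^2\big]}{v+\sigma^2}\quad\text{in case (G)},\qquad
J(v)=\E\frac{\mathsf\Lambda^2}{v\mathsf\Lambda^2+\sigma^2}\quad\text{in case (O)}.
\end{equation}
State evolution is the recursion
\begin{equation}\label{eq:SE}
v_0=1,\qquad v_{t+1}=F_\alpha(v_t),\qquad F_\alpha(v)=\E\big[\mathsf U^2\,\one\{\alpha J(v)\mathsf U^2\le2\}\big],
\end{equation}
stopped if it reaches $0$. The function $J$ is continuous and nonincreasing (Lemma \ref{lem:J}), so $F_\alpha$ is nondecreasing and right-continuous. Hence $v_t$ decreases to
\[
v_*(\alpha)=\max\big(\{0\}\cup\{v\in(0,1]:F_\alpha(v)\ge v\}\big).
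\]
The function $v_*$ is nonincreasing. We write $v_*(\alpha+)$ for its right limit.

\begin{theorem}[Achievability]\label{thm:upper}
Assume (A1)--(A4). For every $\eta>0$, there is an efficient estimator with $\Prob(\|\widehat\beta-\beta\|^2\le v_*(\alpha)+\eta)\to1$.
\end{theorem}

The proof is in Appendix \ref{app:upper}.

\subsection{Optimality among all efficient estimators}

\begin{theorem}[Main theorem]\label{thm:lower}
Assume (A1)--(A4) and Conjecture \ref{conj}. For every efficient estimator and every $\eta>0$,
\[
\Prob\big(\|\widehat\beta(X,y)-\beta\|^2\ge v_*(\alpha+)-\eta\big)\longrightarrow1 .
\]
\end{theorem}

The two theorems match at every continuity point of $v_*$, hence at all but countably many $\alpha$. They also imply a bound for signals with exactly $k$ nonzero entries.

\begin{corollary}[Sparse linear regression]\label{cor:GZ}
Assume (A1), (A3) and Conjecture \ref{conj}. Let $\sqrt k\,\beta$ be uniform among binary vectors with exactly $k$ ones, let $X$ be standard Gaussian, and let $y=X\beta+\sigma_d\varepsilon$. If $\alpha<2(1+\sigma^2)$, then every efficient estimator has $\|\widehat\beta-\beta\|^2\ge1-o(1)$ with probability tending to one.
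\end{corollary}

Both statements are proved in Appendix \ref{app:lower}.

\subsection{Hiding a sparse direction}

For $w\in\R^n$ and $\gamma\in\R^d$ with $\|\gamma\|\le1$, let $\cP(w,\gamma)$ be the law of the matrix with independent rows
\[
x_i\sim\cN(w_i\gamma,\ I-\gamma\gamma^\top).
\]
This is the law of a Gaussian design given $X\gamma+\sqrt{1-\|\gamma\|^2}\,g=w$. In this subsection $k=d^{\theta+o(1)}$, and $n$ is any sequence with $k\lesssim n\lesssim k$.

\begin{definition}\label{def:adm}
A sequence of random pairs $(w,\gamma)$ is \emph{admissible} if all $n+d$ coordinates are independent and
\[
\gamma_j=\bar\gamma_j+b_j(I_j-p_j),\qquad I_j\sim\mathrm{Bernoulli}(p_j),
\]
with deterministic $\bar\gamma_j,b_j,p_j$, and if, for a constant $c>0$ and a sequence $\Delta\gtrsim1$,
\[
|w_i|\lesssim1,\qquad b_j^2\lesssim 1/k,\qquad p_j\lesssim d^{-c},\qquad\|\bar\gamma\|^2\lesssim d^{-c},\qquad\E\|\gamma\|^2\le1-\Delta .
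\]
It is \emph{solvable} if, for some constant $\eta>0$, an efficient algorithm given $X\sim\cP(w,\gamma)$ outputs a unit vector $\widehat\gamma$ with $\ip{\widehat\gamma}{\gamma}\ge\eta$ with noticeable probability.
\end{definition}

By Bernstein's inequality, $\|\gamma\|^2\le1-\Delta/2$ overwhelmingly. We ignore the complementary event.

\begin{theorem}\label{thm:core}
Under Conjecture \ref{conj}, no admissible pair with $\E w=0$ is solvable.
\end{theorem}

The proof is in Appendix \ref{app:core}.

\section{Heuristics and proof overview}

\subsection{Where the constant comes from}

Reveal the coordinates that state evolution recovers, leaving a hidden part of energy $v$. Given $y$, the remaining columns have law $\cP(w,\gamma)$, where $\gamma$ is the rescaled hidden signal and $w$ has independent coordinates. The mean of $w$ provides a Gaussian observation of each hidden coordinate, with squared signal-to-noise ratio $\alpha J(v)\mathsf U^2\log(d/k)$. Below $2\log(d/k)$, this observation leaves each nonzero coordinate among polynomially many equally plausible candidates. Theorem \ref{thm:core} says that the centered part of $w$ does not help an efficient algorithm choose among them. A constant gap in $\alpha$ thus becomes a polynomial gap $d^{c}$, which absorbs all the losses in the reduction.

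\subsection{Removing variance}

Planted clique lets us add a hidden rank-one matrix to independent noise. The law $\cP(w,\gamma)$ instead requires subtracting a multiple of $(G\gamma)\gamma^\top$ from the noise $G$. Doing this directly would need an observation of $\gamma\gamma^\top$ strong enough for PCA to find $\gamma$. However, a product $(G\ell)\phi^\top$ can be planted at full strength when $\phi$ is a polynomial of higher degree than $\ell$ in the clique indicator.

We therefore enlarge the support of $\gamma$ by a small random set, and call the added vector $f$ the \emph{halo}. The enlarged vector $\ell=\gamma+f$ is encoded at low degree. The choice of which of its entries belong to the halo is encoded at higher degree, as $\phi=\gamma-af$. A suitable multiple of $(G\ell)\phi^\top$ then changes the row covariance to
\[
I-\gamma\gamma^\top+a^2ff^\top .
\]
The last term is an additive spike that stays hidden even when $\gamma$ is known. A second use of the conjecture shows that no efficient algorithm notices it.

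\section{Examples}

All statements in this section assume Conjecture \ref{conj}.

\paragraph{Equal magnitudes.} If $|\mathsf U|=1$, the optimal efficient error drops from $1$ to $0$ at $\alpha_c=2/J(1)$.
\begin{center}
\begin{tabular}{ll}
Model & $\alpha_c$\\ \hline
Linear regression, Gaussian design & $2(1+\sigma^2)$\\
Linear regression, orthogonally invariant design & $2/\E[\mathsf\Lambda^2/(\mathsf\Lambda^2+\sigma^2)]$\\
One-bit sensing, $q(z,\varepsilon')=\mathrm{sgn}(z)$ & $\pi(1+\sigma^2)$\\
Any even link, such as phase retrieval & $\infty$
\end{tabular}
\end{center}
For comparison, the statistical threshold for binary linear regression is $2/\log(1+\sigma^{-2})$ when $\theta<1/2$ and $\sigma$ is small \cite{RXZ}.

\paragraph{Vanishing noise.} For the linear link with $\sigma_d\to0$, we have $J(v)=1/v$ for every spectrum. The threshold for efficient consistent estimation is then
\[
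\alpha_c=2\sup_{x>0}\frac{\E[\mathsf U^2\one\{\mathsf U^2\le x\}]}{x}\le2 ,
\]
with equality when $|\mathsf U|=1$. In this sense no efficient decoder improves on the Donoho--Tanner constant.

\section{Discussion}\label{sec:discussion}

\paragraph{Fixed aspect ratio.} The reduction needs $d/k$ to grow polynomially. It does not settle the optimality of Bayes-GVAMP when $n/d$ tends to a positive constant.

\paragraph{Nonlinear links with structured designs.} For a design as in (O) and a nonlinear link, the responses can be simulated from the linear model, so the lower bound of case (O) still holds. It need not be tight. A sharp result would require Theorem \ref{thm:core} for vectors $w$ with dependent coordinates.

\paragraph{The assumption.} The hypergraph order used by the reduction grows as $\alpha$ approaches the threshold. We have not shown that planted clique in ordinary graphs suffices.

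\begin{thebibliography}{99}\small
\bibitem{AV} G. Arpino and R. Venkataramanan. Statistical-computational tradeoffs in mixed sparse linear regression. COLT, 2023.
\bibitem{BEH} A. Bandeira, A. El Alaoui, S. Hopkins, T. Schramm, A. Wein and I. Zadik. The Franz--Parisi criterion and computational trade-offs in high dimensional statistics. NeurIPS, 2022.
\bibitem{BKM} J. Barbier, F. Krzakala, N. Macris, L. Miolane and L. Zdeborov\'a. Optimal errors and phase transitions in high-dimensional generalized linear models. PNAS, 2019.
\bibitem{BR} Q. Berthet and P. Rigollet. Complexity theoretic lower bounds for sparse principal component detection. COLT, 2013.
\bibitem{Bol} E. Bolthausen. An iterative construction of solutions of the TAP equations for the Sherrington--Kirkpatrick model. Comm. Math. Phys., 2014.
\bibitem{BB} M. Brennan and G. Bresler. Reducibility and statistical-computational gaps from secret leakage. COLT, 2020. arXiv:2005.08099.
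\bibitem{BBH} M. Brennan, G. Bresler and W. Huleihel. Reducibility and computational lower bounds for problems with planted sparse structure. COLT, 2018.
\bibitem{BDT} R.-D. Buhai, J. Ding and S. Tiegel. Computational-statistical gaps for improper learning in sparse linear regression. COLT, 2024.
\bibitem{CMW} M. Celentano, A. Montanari and Y. Wu. The estimation error of general first order methods. COLT, 2020.
\bibitem{DT} D. Donoho and J. Tanner. Counting faces of randomly projected polytopes when the projection radically lowers dimension. J. Amer. Math. Soc., 2009.
\bibitem{FJSW} D. Fu, C. Jones, Y. Sohn and A. Wein. Degree-$o(n)$ optimality of approximate message passing. arXiv:2611.35830.
\bibitem{GZ} D. Gamarnik and I. Zadik. Sparse high-dimensional linear regression. Estimating squared error and a phase transition. Ann. Statist., 2022.
\bibitem{GVV} A. Gupte, N. Vafa and V. Vaikuntanathan. Sparse linear regression and lattice problems. TCC, 2024.
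\bibitem{HS} S. Hirahara and N. Shimizu. Planted clique conjectures are equivalent. STOC, 2024.
\bibitem{JB} A. Joseph and A. Barron. Fast sparse superposition codes have near exponential error probability for $R<C$. IEEE Trans. Inform. Theory, 2014.
\bibitem{KKMR} J. Kelner, F. Koehler, R. Meka and D. Rohatgi. Lasso with latents: efficient estimation, covariate rescaling, and computational-statistical gaps. COLT, 2024.
\bibitem{MW} Z. Ma and Y. Wu. Computational barriers in minimax submatrix detection. Ann. Statist., 2015.
\bibitem{MLKZ} A. Maillard, B. Loureiro, F. Krzakala and L. Zdeborov\'a. Phase retrieval in high dimensions: statistical and computational phase transitions. NeurIPS, 2020.
\bibitem{RXZ} G. Reeves, J. Xu and I. Zadik. The all-or-nothing phenomenon in sparse linear regression. COLT, 2019.
\bibitem{SZB} M. J. Song, I. Zadik and J. Bruna. On the cryptographic hardness of learning single periodic neurons. NeurIPS, 2021.
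\bibitem{Tak24} K. Takeuchi. Generalized approximate message-passing for compressed sensing with sublinear sparsity. arXiv:2409.06320.
\bibitem{Tak25} K. Takeuchi. Generalized orthogonal approximate message-passing for sublinear sparsity. arXiv:2512.03326.
\bibitem{Tro} J. Tropp. User-friendly tail bounds for sums of random matrices. Found. Comput. Math., 2012.
\bibitem{Ver} R. Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.
\bibitem{ZG} I. Zadik and D. Gamarnik. High dimensional linear regression using lattice basis reduction. NeurIPS, 2018.
\bibitem{ZJVM} Y. Zhang, H. C. Ji, R. Venkataramanan and M. Mondelli. Optimal estimation in orthogonally invariant generalized linear models: spectral initialization and approximate message passing. arXiv:2602.09240.
\bibitem{ZWJ} Y. Zhang, M. Wainwright and M. Jordan. Lower bounds on the performance of polynomial-time algorithms for sparse linear regression. COLT, 2014.
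\end{thebibliography}

\appendix

\section{Proof of Theorem \ref{thm:core}}\label{app:core}

Conjecture \ref{conj} is assumed throughout this appendix and the next.

\subsection{Linear images of the clique}

Fix $r_0\ge2$ and $\epsilon>0$. Let $\kappa=d^{\Theta(1)}$ and $M=\lceil\kappa^{1+\epsilon}\rceil$. For $\pi\in[M]^\kappa$ and $l\in[\kappa]^j$, write $\pi_l=(\pi_{l_1},\dots,\pi_{l_j})$. Define the vector $\mathbf x_j$, indexed by $(l,t)\in[\kappa]^j\times[M]^j$, by
\[
\mathbf x_j(l,t)=\one\{t=\pi_l\}.
\]
Repeated entries in $l$ are allowed, so $\mathbf x_{i+j}$ reshapes to $\mathbf x_i\mathbf x_j^\top$. Put $\mathbf x(\pi)=(\mathbf x_1,\dots,\mathbf x_{r_0})$.

Let $(\Theta,S)$ be random arrays of polynomial size. Call the pair \emph{representable} if $\Theta$ can be coupled with a random linear map $L$ such that $\|L\|\le\kappa^{-1/8}$ and, for every fixed $\pi$, the law of $(\Theta,L\mathbf x(\pi))$ is within $d^{-\omega(1)}$ of that of $(\Theta,S)$ in total variation.

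\begin{lemma}\label{lem:source}
If $(\Theta,S)$ is representable and $G_1$ is independent of it, then no efficient test distinguishes $(\Theta,S+G_1)$ from $(\Theta,G_1)$ with noticeable advantage.
\end{lemma}

\begin{proof}
Suppose that such a test exists. Take a hypergraph instance with $s=r_0+1$ and $\kappa+R$ parts, where $R$ is a large constant. Guess the planted vertices in the last $R$ parts, and divide these guessed vertices into disjoint groups of size $s$.

\emph{Bits.} An index $(l,t)$ determines the vertex set $\{(l_i,t_i)\}_i$. If this set has two vertices in one part, assign a fresh fair bit to the index. Otherwise, complete the set to size $s$ with vertices from one group and read that hyperedge. Only boundedly many indices share a vertex set, and we give them different groups. Distinct indices then read distinct hyperedges. Under the null law, the bits are independent and fair. Under the planted law with a correct guess, they equal $1$ on the support of $\mathbf x(\pi)$ and are independent and fair elsewhere.

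\emph{Gaussians.} Let $\mu=1/\log d$ and let $\varphi$ be the standard normal density. Let $\varphi_1$ be the density of $\cN(\mu,1)$ conditioned on $\{z:\varphi(z-\mu)\le\frac32\varphi(z)\}$. This event is overwhelming, so $\varphi_1\le2\varphi$. Replace each bit $1$ by a draw from $\varphi_1$, and each bit $0$ by a draw from $2\varphi-\varphi_1$. The resulting vector $Z$ is $\cN(0,I)$ under the null law. In the planted case it is within $d^{-\omega(1)}$ of $\cN(\mu\mathbf x(\pi),I)$.

\emph{Amplification.} Draw $T=\lfloor\kappa^{1/8}\rfloor$ independent copies of $(\Theta,L)$, and stack the maps into $\mathbf L$. Then $\|\mathbf L\|\le\kappa^{-1/16}\le\mu$. Given the copies, the vector
\[
\mu^{-1}\mathbf LZ+(I-\mu^{-2}\mathbf L\mathbf L^\top)^{1/2}g
\]
has law $\cN(0,I)$ or, up to the same error, $\cN(\mathbf L\mathbf x(\pi),I)$. Thus, given $\pi$ and up to $d^{-\omega(1)}$, we have $T$ independent samples from one of the two laws in the statement. Apply the test to each, and compare the acceptance frequency with the midpoint of the two acceptance probabilities. By Hoeffding's inequality, the error probability is $d^{-\omega(1)}$.

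Finally, try all $M^R$ guesses and answer ``planted'' if any of them does. The total error tends to zero, which contradicts Conjecture \ref{conj}.
\end{proof}

\subsection{The centered case}

\begin{proposition}\label{prop:centered}
No admissible pair with $\E w=0$ and $\bar\gamma=0$ is solvable.
\end{proposition}

\begin{proof}
Set
\[
h=\frac\Delta4,\qquad a=\frac{1-h}{h},\qquad N=1-\frac\Delta2,\qquad\chi=\frac{a-1}{aN},\qquad1-\tau^2=\frac{N}{1-a^{-2}} .
\]
Since $a\ge3/\Delta$, we have $\Delta/3\le\tau^2\le\Delta/2$. In particular $a,\chi,1/\tau\lesssim1$.

\paragraph{Step 1: the halo.}
Independently for each $j$, draw $K_j\sim\mathrm{Bernoulli}(p_j/(1-h+hp_j))$. If $K_j=0$, set $I_j=0$. If $K_j=1$, set $I_j=1$ with probability $1-h+hp_j$. Then $I_j\sim\mathrm{Bernoulli}(p_j)$. Define
\[
\ell_j=\begin{cases}b_j(1-p_j),&K_j=1,\\-b_jp_j/(1-h),&K_j=0,\end{cases}
\qquad f=\ell-\gamma,\qquad\phi=\gamma-af .
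\]
Checking both values of $K_j$ gives $\E[\gamma_j\mid K_j]=(1-h)\ell_j$, so $\E\ell_j=0$. Also $\ell_j=\gamma_j$ when $I_j=1$. Since both variables are centered, $\E[\ell_j\mid I_j]=\gamma_j$. It follows that
\begin{equation}\label{eq:halo}
\E[f_j\mid I_j]=0,\qquad\E[\phi_j\mid K_j]=0,\qquad\gamma=(1-h)\ell+h\phi,\qquad\E\ell_j^2=\frac{\E\gamma_j^2}{1-h}.
\end{equation}
In particular $\E\|\ell\|^2\le1-3\Delta/4$, and $\phi_j=0$ whenever $K_j=0$.

The event $\|\ell\|^2\le N$ is overwhelming. On it, put $\psi=G\ell+\sqrt{N-\|\ell\|^2}\,g'\in\R^n$. Given $(\gamma,f)$, the rows of $G-\chi\psi\phi^\top$ are independent centered Gaussians with covariance
\[
I-\chi(\phi\ell^\top+\ell\phi^\top)+\chi^2N\phi\phi^\top .
\]
Substitute $\ell=\gamma+f$ and $\phi=\gamma-af$. The coefficient of $\gamma f^\top+f\gamma^\top$ is $\chi(a-1)-\chi^2Na=0$. The other terms give
\[
I-\frac{1-a^{-2}}{N}\big(\gamma\gamma^\top-a^2ff^\top\big).
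\]
Now define
\begin{equation}\label{eq:Xhalo}
S_1=\tau^{-1}\big(w\gamma^\top-\sqrt{1-\tau^2}\,\chi\psi\phi^\top\big),\qquad
\widetilde X=\sqrt{1-\tau^2}\,G+\tau(S_1+G_1).
\end{equation}
By the choice of $\tau$, given $(w,\gamma,f)$, the rows of $\widetilde X$ are independent with laws
\begin{equation}\label{eq:halolaw}
\cN\big(w_i\gamma,\ I-\gamma\gamma^\top+a^2ff^\top\big).
\end{equation}

\paragraph{Step 2: encoding the vectors.}
Fix an integer $r\ge\max(4,3/c)$. Take $r_0=2r+3$, $\kappa=\lceil n^{1/(2r)}\rceil$ and $\epsilon=1/(2r+4)$. Then
\begin{equation}\label{eq:sizes}
n\le\kappa^{2r},\qquad b_j^2\lesssim\kappa^{-2r},\qquad p_j\lesssim\kappa^{-6},\qquad M^i\lesssim\kappa^{i+1/2}\quad(i\le r+2).
\end{equation}
We construct random matrices such that, for every fixed $\pi$, the tuple
\[
(G,\ A_w\mathbf x_r,\ A_\ell\mathbf x_{r+1},\ A_\phi\mathbf x_{r+2},\ A_\psi\mathbf x_{r+1})
\]
has the law of $(G,w,\ell,\phi,\psi)$, up to $d^{-\omega(1)}$. Unspecified entries are zero. All bounds in this step hold overwhelmingly.

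\emph{The vector $w$.} Assign the rows $i\in[n]$ to cells $l(i)\in[\kappa]^r$ as evenly as possible. For each $t\in[M]^r$, let the entry of $A_w$ in row $i$ and column $(l(i),t)$ be an independent copy of $w_i$. By Lemma \ref{lem:norms}(i),
\[
\|A_w\|^2\lesssim n\kappa^{-r}+M^r\lesssim\kappa^{r+1/2}.
\]

\emph{The vector $\ell$.} Assign the coordinates $j\in[d]$ one at a time to cells $(l(j),l'(j))\in[\kappa]^{r+1}\times[\kappa]$, always choosing a cell with the least total of $\E\ell_j^2$ so far. Each cell ends with total at most $\kappa^{-r-2}\E\|\ell\|^2+\max_j\E\ell_j^2$. For each $t\in[M]^{r+1}$, draw an independent copy $K_{j,t}$ of $K_j$. Put the corresponding value of $\ell_j$ in row $j$ and column $(l(j),t)$ of $A_\ell$. By Lemma \ref{lem:norms}(i) and \eqref{eq:sizes},
\[
\|A_\ell\|^2\lesssim\kappa^{-r-1}+M^{r+1}\kappa^{-2r-6}+\kappa^{-2r}\lesssim\kappa^{-r-1}.
\]
The squared norm of each column has mean at most $(1-3\Delta/4+d^{-\Omega(1)})\kappa^{-r-1}$ and is a sum of independent terms of size $\lesssim\kappa^{-2r}$. By Bernstein's inequality, all these squared norms are at most $N\kappa^{-r-1}$.

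\emph{The vector $\phi$.} For each $(t,t')\in[M]^{r+1}\times[M]$, independently draw $I_{j,t,t'}$ from the law of $I_j$ given $K_j=K_{j,t}$. Put the corresponding value of $\phi_j$ in row $j$ and column $((l(j),l'(j)),(t,t'))$ of $A_\phi$. Given all the $K_{j,t}$, these entries are independent and centered by \eqref{eq:halo}, and their squares are $\lesssim b_j^2K_{j,t}$. By Chernoff's bound, the variances in each column sum to $\lesssim\kappa^{-r-2}+\kappa^{-2r}$, and those in row $j$ sum to $\lesssim Mb_j^2(M^{r+1}p_j+1)$. Since $r\ge4$, Lemma \ref{lem:norms}(i) gives
\[
\|A_\phi\|^2\lesssim\kappa^{-r-2}.
\]

\emph{The vector $\psi$.} Choose a diagonal matrix $D$ so that all diagonal entries of $A_\ell^\top A_\ell+D^2$ equal $N\kappa^{-r-1}$. Set $A_\psi=GA_\ell+G'D$. The matrix $A_\ell^\top A_\ell+D^2$ has trace $NM^{r+1}$ and norm $\lesssim\kappa^{-r-1}$. By Lemma \ref{lem:norms}(ii),
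\[
\|A_\psi\|^2\lesssim M^{r+1}+n\kappa^{-r-1}\lesssim\kappa^{r+3/2}.
\]

To check the joint law, fix $\pi$. Each row of $A_w$, $A_\ell$ and $A_\phi$ contributes exactly one entry to the product with $\mathbf x$. For coordinate $j$, these entries use $K_{j,t}$ and $I_{j,t,t'}$ with the same $t=\pi_{l(j)}$. Hence $(w,\ell,\phi)$ has the required law. The $\kappa^{r+1}$ selected columns of $A_\ell$ have disjoint supports, so $\|D\mathbf x_{r+1}\|^2=N-\|\ell\|^2$. This gives the required law of $\psi$.

The map $Z\mapsto AZB^\top$ has norm $\|A\|\|B\|$ and sends $\mathbf x_i\mathbf x_j^\top$ to $(A\mathbf x_i)(B\mathbf x_j)^\top$. We have shown that
\begin{equation}\label{eq:products}
\|A_w\|\|A_\ell\|,\quad\|A_w\|\|A_\phi\|,\quad\|A_\psi\|\|A_\phi\|,\quad\|A_\ell\|,\quad\|A_\phi\|\ \lesssim\ \kappa^{-1/4}.
\end{equation}
Since $\gamma=(1-h)\ell+h\phi$, it follows that
\begin{equation}\label{eq:rep}
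\Theta=G,\qquad S=\big(S_1,\ (\log d)\gamma\big)\qquad\text{is representable.}
\end{equation}
On the exceptional event where a bound fails, we take $L=0$.

\paragraph{Step 3: the halo is not noticed.}
Suppose that an efficient algorithm achieves $\ip{\widehat\gamma}{\gamma}\ge\eta$ on $\cP(w,\gamma)$ with noticeable probability $\delta$. Let $X_0$ have independent rows $\cN(w_i\gamma,(1-\tau^2)I-\gamma\gamma^\top)$, and consider
\[
\Theta=(\gamma,X_0),\qquad S=(a/\tau)\,gf^\top .
\]
This pair is representable. Indeed, condition the entries of $g$ to lie in $[-\log d,\log d]$, which is overwhelming, and encode $g$ as we encoded $w$. Given $\Theta$, the $f_j$ are independent and centered, with $f_j^2\lesssim b_j^2$ and variances $\lesssim\E\ell_j^2$. So $f$ can be encoded like $\ell$, using its conditional law. The first bound in \eqref{eq:products} applies.

Now $X_0+\tau G_1$ has law $\cP(w,\gamma)$, while $X_0+\tau(S+G_1)$ has the law \eqref{eq:halolaw}. Success can be checked from $\Theta$. By Lemma \ref{lem:source}, the algorithm succeeds under \eqref{eq:halolaw} with probability at least $\delta/2$.

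\paragraph{Step 4: contradiction.}
Consider the following test for the pair \eqref{eq:rep}. On input $(G,(Z_1,z_2))$, run the algorithm on $\sqrt{1-\tau^2}\,G+\tau Z_1$, and accept if $\ip{\widehat\gamma}{z_2}\ge\frac\eta2\log d$. If $(Z_1,z_2)$ is $S$ plus noise, the algorithm receives $\widetilde X$ from \eqref{eq:Xhalo}, and $z_2$ is $(\log d)\gamma$ plus independent noise. The test then accepts with probability at least $\delta/3$. If $(Z_1,z_2)$ is pure noise, then $\ip{\widehat\gamma}{z_2}\sim\cN(0,1)$, and the test accepts with probability $d^{-\omega(1)}$. This contradicts Lemma \ref{lem:source}.
\end{proof}

\subsection{Removing the means}

We deduce Theorem \ref{thm:core} from Proposition \ref{prop:centered}. Suppose that $(w,\gamma)$ is admissible and solvable, with $\E w=0$. Let $T=\lceil2/c\rceil$, and now set $\tau^2=\Delta/(8T+4)$.

We use two operations. Each reveals side information and simulates the old instance from a new one. By averaging, the side information can be fixed inside any overwhelming event while keeping the success probability noticeable. The new $\gamma$ is the old one, shifted by a vector of norm $o(1)$ and multiplied by a scalar at least $1$. Both operations therefore preserve solvability.

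\paragraph{Centering $\gamma$.}
Suppose $\E w=0$ and $\bar\gamma\ne0$. Put
\[
\gamma^\circ=\frac{\gamma-\bar\gamma}{\sqrt{1-\tau^2}},\qquad t=\frac{\|\bar\gamma\|}{\tau},\qquad
C=\Big[\sqrt{1-\tau^2}\,I\ \ \ \tau\frac{\bar\gamma}{\|\bar\gamma\|}\Big].
\]
Then $\|C\|\le1$, and $C$ maps $(\gamma^\circ,t)\in\R^{d+1}$ to $\gamma$. The row-wise map $x\mapsto Cx+\cN(0,I-CC^\top)$ therefore turns $\cP(w,(\gamma^\circ,t))$ into $\cP(w,\gamma)$.

Reveal the last column $z=tw+\sqrt{1-t^2}\,g$, which is independent of $\gamma$. By Gaussian conditioning, the other columns have law $\cP(w',\gamma')$, where
\[
\gamma'=\frac{\gamma^\circ}{\sqrt{1-t^2}},\qquad w'=\frac{w-tz}{\sqrt{1-t^2}} .
\]
Given $z$, the $w_i$ remain independent. Their laws are reweighted by $\exp\{(tw_iz_i-t^2w_i^2/2)/(1-t^2)\}$. On the overwhelming event $\max_i|z_i|\le\log d$, this factor differs from $1$ by $\lesssim t$. Hence
\begin{equation}\label{eq:B}
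\E\gamma'=0,\qquad\|\E[w'\mid z]\|^2\lesssim n\|\bar\gamma\|^2 .
\end{equation}

\paragraph{Centering $w$.}
Suppose $\bar\gamma=0$, and suppose $m=\E w$ satisfies $\|m\|^2\lesssim kd^{-c}$. Put $w'=w-m$ and $\gamma'=\gamma/\sqrt{1-\tau^2}$. Reveal $Z=m\gamma^\top+\tau G$. If $X'\sim\cP(w',\gamma')$, then $\sqrt{1-\tau^2}\,X'+Z\sim\cP(w,\gamma)$.

Given $Z$, the $I_j$ remain independent. Overwhelmingly, their log-odds move by $\lesssim|b_j|\|m\|\lesssim d^{-c/2}$. The new probabilities thus satisfy $|p_j'-p_j|\lesssim p_j|b_j|\|m\|$. Since $\sum_jb_j^2p_j\le2$,
\begin{equation}\label{eq:A}
\E w'=0,\qquad\|\E[\gamma'\mid Z]\|^2\lesssim\|m\|^2\sum_jb_j^4p_j^2\lesssim\frac{d^{-c}}{k}\|m\|^2 .
\end{equation}

\paragraph{Iteration.}
By \eqref{eq:B} and \eqref{eq:A}, applying the two operations in turn multiplies $\|\bar\gamma\|^2$ by $\lesssim d^{-c}$. Do this $T$ times and then center $\gamma$ once more, stopping early if both means vanish. Each operation multiplies $\E\|\gamma\|^2$ by at most $(1-\tau^2)^{-1}$, up to an additive $d^{-\Omega(1)}$. So every pair along the way is admissible with $\Delta/2$ in place of $\Delta$.

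The final pair has $\bar\gamma=0$ and $\|\E w\|^2\lesssim nd^{-2}\lesssim d^{-1}$. The total variation distance between $\cP(w,\gamma)$ and $\cP(w-\E w,\gamma)$ is at most $\|\E w\|/\sqrt{1-\|\gamma\|^2}\lesssim d^{-1/2}$. Thus $(w-\E w,\gamma)$ is solvable, contradicting Proposition \ref{prop:centered}. \qed

\section{Proofs of Theorem \ref{thm:lower} and Corollary \ref{cor:GZ}}\label{app:lower}

\subsection{Gaussian designs}

For a Markov kernel $Q$, let $J_Q$ be the first expression in \eqref{eq:J}, with $\mathsf Y\sim Q(\cdot\mid\mathsf P+\sqrt{v+\sigma^2}\,\mathsf W)$. We allow a different kernel in each row.

\begin{proposition}\label{prop:gauss}
Assume (A1)--(A3). Let $X$ be standard Gaussian, and let $y_i\sim Q_i(\cdot\mid\ip{x_i}{\beta}+\sigma_d\varepsilon_i)$ independently, where the kernels may depend on $i$ and $d$. Suppose that $v\in(0,1]$, $\bar J\ge0$ and $\alpha'>\alpha$ satisfy
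\[
\limsup\frac1n\sum_iJ_{Q_i}(v)\le\bar J,\qquad v\le\E\big[\mathsf U^2\one\{\alpha'\bar J\,\mathsf U^2\le2\}\big].
\]
Then $\Prob(\|\widehat\beta-\beta\|^2\le v-\eta)\to0$ for every efficient estimator and every $\eta>0$.
\end{proposition}

\begin{proof}
Suppose that this probability stays bounded away from zero.

\paragraph{Step 1: reveal part of the signal.}
Call a nonzero coordinate eligible if $\alpha'\bar Jk\beta_j^2\le2$. Mark each eligible coordinate independently, with probability chosen so that the marked part $\hid$ has $\E\|\hid\|^2=v$. Reveal $\vis=\beta-\hid$ and the corresponding columns, and put $P=X\vis$. From now on $X$ denotes the matrix in which those columns have been replaced by fresh Gaussian ones.

Given $\vis$, we can write $\hid_j=u_jI_j/\sqrt k$ outside its support. Here the $u_j$ are i.i.d.\ and bounded, with $\alpha'\bar Ju_j^2\le2$, and the $I_j$ are independent Bernoulli variables with mean $\Theta(k/d)$.

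Let $\widehat\gamma$ be the unit vector along $\widehat\beta-\vis$. With probability tending to one, $\|\hid\|^2\ge v-\eta/2$. In that case, error at most $v-\eta$ implies $\ip{\widehat\gamma}{\hid}\ge\sqrt{\eta/2}$. We call this last event \emph{success}.

\paragraph{Step 2: fix the total variance.}
Take a grid of spacing $\sigma_d^2/(\sqrt n\log d)$ in the interval $v+\sigma_d^2\pm(\log d)/\sqrt k$. It has $d^{o(1)}$ points. For a grid point $V$, let $E_V$ be the event that $V$ is the first point within one spacing of $\|\hid\|^2+\sigma_d^2$. These events are disjoint, and their union has probability $1-o(1)$.

Define a model $\Prob_V$ as follows. Draw $\beta$ and the revealed columns as before. Draw independent $w_i\sim\cN(0,1)$, conditioned on $|w_i|\le\log d$. Then set
\[
\gamma=\hid/\sqrt V,\qquad y_i\sim Q_i(\cdot\mid P_i+\sqrt V\,w_i),\qquad X\sim\cP(w,\gamma).
\]
Without the truncation of $w$, this is the original model with noise variance $V-\|\hid\|^2$ in place of $\sigma_d^2$. On $E_V$, the two variances have ratio $1+o(n^{-1/2})$. So, given $\beta\in E_V$, the two models are uniformly $o(1)$ apart in total variation. Therefore $\sum_V\Prob_V(\text{success},E_V)$ stays bounded away from zero.

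Under $\Prob_V$, given $\vis$, the triple $(P,w,y)$ is independent of $\gamma$. Given $(\vis,P,y)$, the $w_i$ are independent. Denote their conditional means by $m_i$. Fix a small constant $\epsilon>0$, and append to $X$ a row $0$ with $w_0=m_0=\sqrt{\epsilon n}$, which the estimator ignores. Put $\widehat m=m/\|m\|$ and $\zeta=\ip{\widehat m}{w-m}$. Let $\mathcal G$ be the event that
\[
|\mathrm{supp}\,\vis|\le2k,\quad\big|\|\vis\|^2-(1-v)\big|\le k^{-1/3},\quad\|m\|^2\le n(V\bar J+2\epsilon),\quad|\zeta|\le(\log d)^{1/3}.
\]
The first two conditions hold with probability $1-o(1)$. Given any such $\vis$, the last two hold with probability $1-o(1)$, uniformly in $V$. For the third, use Lemma \ref{lem:J}, the bound $\E m_i^4\le3$ for $i\ge1$, and Chebyshev's inequality. For the fourth, use
\[
\E\zeta^2\le\frac1{\epsilon n}\sum_{i\ge1}\E\big[m_i^2(w_i-m_i)^2\big]=O(1).
\]
Given $\vis$, the events $E_V$ and $\mathcal G$ are independent. Hence $\sum_V\Prob_V(E_V,\mathcal G^c)=o(1)$. It follows that $\Prob_V(\text{success},E_V,\mathcal G)$ is noticeable for some grid point $V$, which we now fix.

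\paragraph{Step 3: separate the mean of $w$.}
Given $(w,m,\gamma)$, the vector $X^\top\widehat m$ is independent of $(I-\widehat m\widehat m^\top)X$ and has law $\cN((\|m\|+\zeta)\gamma,\ I-\gamma\gamma^\top)$. Replace it by
\[
\xi\sim\cN(\|m\|\gamma,\ I).
\]
With $s=\|\gamma\|$, the density of the old law with respect to the new one is at most
\[
\sup_{x\in\R}\frac1{\sqrt{1-s^2}}\exp\Big\{\frac{x^2}2-\frac{(x-\zeta s)^2}{2(1-s^2)}\Big\}\le\frac{e^{\zeta^2/2}}{\sqrt{1-s^2}} .
\]
On $E_V\cap\mathcal G$ we have $1-s^2\ge\sigma_d^2/(2V)$, so this bound is $d^{o(1)}$. The event $\{\text{success}\}\cap\mathcal G$ therefore remains noticeable when the design is
\begin{equation}\label{eq:sim}
X=\widehat m\xi^\top+(I-\widehat m\widehat m^\top)X^\circ,\qquad X^\circ\sim\cP(w-m,\gamma).
\end{equation}
Fix $\vis$, the revealed columns and $y$ so that the first three conditions of $\mathcal G$ hold and success is still noticeable.

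\paragraph{Step 4: reveal $\xi$.}
Reveal $\xi$ and all the $u_j$. Then $\xi_j=\mu_jI_j+\cN(0,1)$, where $\mu_j=\|m\|u_j/\sqrt{kV}$. The $u_j$ are bounded and $\alpha\bar Ju_j^2\le2\alpha/\alpha'$. So, for small enough $\epsilon$, there is a constant $\rho<1$ with
\[
\mu_j^2\le(\alpha+o(1))\,u_j^2\,(\bar J+2\epsilon/V)\log(d/k)\le2\rho\log(d/k).
\]
The $I_j$ remain independent. Let $p_j$ be their posterior means, and put $c_1=(1-\rho)(1-\theta)/2$. Given $I_j=1$, the posterior log-odds equal
\[
\log(k/d)+O(1)+\mu_j^2/2+\mu_jg_j\le-(2c_1-o(1))\log d+\mu_jg_j .
\]
Hence $\Prob(p_j>d^{-c_1}\mid I_j=1)\le d^{-\Omega(1)}$.

Also reveal $I_j$ whenever $p_j>d^{-c_1}$. For all known coordinates take $b_j=p_j=0$ and $\bar\gamma_j=\gamma_j$. For the others take $b_j=u_j/\sqrt{kV}$ and $\bar\gamma_j=b_jp_j$. Then
\[
\E\|\bar\gamma\|^2\le d^{-c_1}\E\|\gamma\|^2+\E\sum_{j\text{ known}}\gamma_j^2\le d^{-\Omega(1)}.
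\]
Moreover, $\|\gamma\|^2$ has mean $(v+O(k/d))/V$ and variance $O(1/k)$. Its conditional expectation has the same mean and no larger variance. By the inequalities of Markov and Chebyshev, with probability $1-d^{-\Omega(1)}$ the conditional law of $(w-m,\gamma)$ satisfies Definition \ref{def:adm}, with some fixed $c>0$ and $\Delta=\sigma_d^2/(4V)$.

Fix revealed values for which this holds and success is noticeable. By \eqref{eq:sim}, the estimator can be run from $X^\circ$ alone. So $(w-m,\gamma)$ is admissible and solvable, and its first component is centered. This contradicts Theorem \ref{thm:core}.
\end{proof}

For case (G) of Theorem \ref{thm:lower}, take any $\alpha'>\alpha$ with $v=v_*(\alpha')>0$. Apply the proposition with $\bar J=J(v)$, and let $\alpha'\downarrow\alpha$.

\subsection{Orthogonally invariant designs}\label{app:orth}

Fix $\epsilon\in(0,1)$. Let $\mathcal M_\pm$ be the linear models with standard Gaussian design $G$ and noise covariance $(1\pm\epsilon)\sigma_d^2\Lambda^{-2}$. Put $B=(GG^\top/d)^{1/2}$. Then $B^{-1}G/\sqrt d$ has the law of $H^\top$ and is independent of $B$. Also $\|B-I\|\to0$ in probability, because $n/d\to0$.

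Given $(G,y)$ from $\mathcal M_-$, multiply both by $O\Lambda B^{-1}$. The design now has the law in (O). With probability tending to one, the noise covariance is at most $\sigma_d^2I$, and we add independent noise to make it equal. Conversely, given $(X,y)$ from (O), draw an independent $B$, multiply by $B\Lambda^{-1}O^\top$, and add noise to obtain $\mathcal M_+$. So $\mathcal M_-$ efficiently simulates (O), and (O) efficiently simulates $\mathcal M_+$.

The model $\mathcal M_-$ fits Proposition \ref{prop:gauss}. Take the common noise level to be a small constant multiple of $\sigma_d$, and let $Q_i$ add the rest. The average of $J_{Q_i}(v)$ tends to
\[
\E\frac1{v+(1-\epsilon)\sigma^2/\mathsf\Lambda^2}\le\frac{J(v)}{1-\epsilon}.
\]
Given $\alpha''>\alpha$ with $v=v_*(\alpha'')>0$, choose $\epsilon$ so that $\alpha'=(1-\epsilon)\alpha''>\alpha$. Apply the proposition with $\bar J=J(v)/(1-\epsilon)$, and let $\alpha''\downarrow\alpha$. This proves Theorem \ref{thm:lower}. \qed

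\subsection{Proof of Corollary \ref{cor:GZ}}

Suppose that an efficient estimator has error at most $1-\eta$ with probability bounded away from zero. Choose $\epsilon>0$ with $\alpha<2(1+(1-\epsilon)^2\sigma^2)$. Consider the linear model (G) with $\mathsf U=1$, dimension $d-k$, sparsity parameter $k_0=k-k^{2/3}$, noise level $(1-\epsilon)\sigma_d$, and $n+\lceil\sqrt n\rceil$ samples. For this model $v_*(\alpha+)=1$.

Multiply $y$ by $\sqrt{k_0/k}$ and add noise to reach level $\sigma_d$. For each $K\in\{0,\dots,k\}$, do the following on the first $n$ samples. Append $k$ Gaussian columns, add $k^{-1/2}$ times the sum of $k-K$ of them to $y$, and permute all columns at random. Run the estimator and keep the original coordinates.

With probability tending to one, the true support size is at most $k$. For that value of $K$, the instance has exactly the law in the corollary. On the held-out samples, the mean squared residual of each candidate equals its squared error plus $\sigma_d^2$, up to a factor $1+o(1)$. This holds for all $k+1$ candidates at once, by chi-square concentration. Selecting the best candidate and undoing the scaling contradicts Theorem \ref{thm:lower}. \qed

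\section{Proof of Theorem \ref{thm:upper}}\label{app:upper}

All limits here are in probability. Consider case (G) first. If $J(1)=0$, then $v_*=1$ and the zero estimator suffices. So assume $J>0$.

For a level $u\in(0,\infty]$, split $\beta=\beta^>+\beta^\le$ according to whether $\sqrt k|\beta_j|>u$, and put $v=\E[\mathsf U^2\one\{|\mathsf U|\le u\}]$. We maintain an estimate $\widehat\beta$ with $O(k)$ nonzero entries and $\|\widehat\beta-\beta^>\|\to0$, so that $\|\widehat\beta-\beta\|^2\to v$. We start from $u=\infty$ and $\widehat\beta=0$, and stop if $v=0$.

\paragraph{One step.}
The function $f_*=\E[\mathsf W\mid\mathsf P,\mathsf Y]/(\sqrt{v+\sigma^2}\,J(v))$ satisfies
\[
\E[f_*\mathsf P]=0,\qquad\E[f_*\mathsf W]=\sqrt{v+\sigma^2},\qquad\E f_*^2=1/J(v).
\]
Approximate it in $L^2$ by a bounded Lipschitz piecewise linear function, subtract a multiple of $\mathsf P$, and rescale. This gives a Lipschitz $f$ that satisfies the first two identities, with $s^2=\E f^2$ arbitrarily close to $1/J(v)$. Choose $u_1>s\sqrt{2/\alpha}$ that is not an atom of $|\mathsf U|$. The update is
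\[
z=\frac1nX^\top f(X\widehat\beta,y),\qquad\widehat\beta_j\leftarrow\widehat\beta_j+z_j\one\{\sqrt k|z_j|>u_1\}.
\]

\paragraph{Analysis.}
Let $\Pi$ be the projection onto the span of $\beta^>$ and $\beta^\le$, and put $f^\circ=f(X\beta^>,y)$. Given $\beta$, the matrix $X(I-\Pi)$ is independent of $(X\Pi,f^\circ)$. By the law of large numbers, the two identities and the $L^1$ continuity used in Lemma \ref{lem:J}, we have $\|\Pi X^\top f^\circ/n-\beta^\le\|\to0$ and $\|f^\circ\|^2/n\to s^2$.

For every constant $C$, a union bound gives $\max_{|S|\le Ck}\|X_S\|=O(\sqrt n)$, where $X_S$ consists of the columns in $S$. Hence $\|f(X\widehat\beta,y)-f^\circ\|=o(\sqrt n)$. Together these facts give
\[
z=\beta^\le+(s+o(1))\frac g{\sqrt n}+e,\qquad\max_{|S|\le Ck}\|e_S\|\to0\quad\text{for every }C.
\]
Fix $u_2\in(s\sqrt{2/\alpha},u_1)$. Only $o(k)$ entries of the Gaussian term exceed $u_2/\sqrt k$ in magnitude, and only $o(k)$ entries of $e$ exceed $(u_1-u_2)/\sqrt k$. So $o(k)$ coordinates outside the support of $\beta^\le$ pass the threshold. Their total squared size is $o(1)$, since $\max_jg_j^2/n=O(1/k)$.

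On the support of $\beta^\le$, the squared distance between $z$ and $\beta^\le$ is $O(k/n)+o(1)=o(1)$. Since $u_1$ is not an atom, the thresholded vectors are also $o(1)$ apart. The invariant therefore holds at level $\min(u,u_1)$.

Taking $u_1$ close to $\sqrt{2/(\alpha J(v))}$ makes the new value of $v$ at most $F_\alpha(v)$ plus an arbitrarily small constant. Since $F_\alpha$ is monotone and right-continuous, finitely many steps bring the error below $v_*(\alpha)+\eta$.

In case (O), first pass to $\mathcal M_+$ as in Appendix \ref{app:orth}. Let $\sigma_i^2$ be its noise variances, and let $J_+(v)=\lim\frac1n\sum_i(v+\sigma_i^2)^{-1}\ge J(v)/(1+\epsilon)$. The same proof applies with $f_i(p,y)=(y-p)/((v+\sigma_i^2)J_+(v))$ in row $i$. Here $s^2=1/J_+(v)$, which is arbitrarily close to $1/J(v)$ for small $\epsilon$. \qed

\section{Auxiliary lemmas}

\begin{lemma}\label{lem:J}
For every kernel $Q$, the function $J_Q$ is continuous and nonincreasing on $(0,1]$. Moreover, fix $v>0$, and let $a\to1-v$ and $V\to v+\sigma^2$. Let $\mathsf A,\mathsf W$ be independent standard Gaussians, with $\mathsf W$ possibly conditioned on $|\mathsf W|\le\log d$, and let $\mathsf Y\sim Q(\cdot\mid\sqrt a\,\mathsf A+\sqrt V\,\mathsf W)$. Then, uniformly in $Q$,
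\[
\E\big[\E[\mathsf W\mid\mathsf A,\mathsf Y]^2\big]\to(v+\sigma^2)J_Q(v).
\]
\end{lemma}

\begin{proof}
The left side equals $\sup_f\E[2f(\mathsf A,\mathsf Y)\mathsf W-f(\mathsf A,\mathsf Y)^2]$. Since $\E\mathsf W^4\le3$, restricting to $|f|\le C$ lowers the supremum by at most $3/C^2$. Let $p(x,z)$ be the density of $(\mathsf A,\sqrt a\,\mathsf A+\sqrt V\,\mathsf W)$. Both $p$ and $p(x,z)(z-\sqrt a\,x)/\sqrt V$ converge in $L^1$. So the restricted supremum converges uniformly in $Q$. This proves the last claim, and also continuity.

For monotonicity, take $v'<v$. Couple the two experiments so that $\mathsf P'=\mathsf P+\cN(0,v-v')$ and both have the same channel input $\mathsf Z$. Gaussian regression gives
\[
\E\Big[\frac{\mathsf W'}{\sqrt{v'+\sigma^2}}\,\Big|\,\mathsf P,\mathsf Z\Big]=\frac{\mathsf W}{\sqrt{v+\sigma^2}} .
\]
Also $\E[\mathsf W'\mid\mathsf P,\mathsf P',\mathsf Y]=\E[\mathsf W'\mid\mathsf P',\mathsf Y]$. Conditioning on $(\mathsf P,\mathsf Y)$ and applying Jensen's inequality gives $J_Q(v)\le J_Q(v')$.
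\end{proof}

\begin{lemma}\label{lem:norms}
Let all matrix dimensions be polynomial in $d$.
\begin{enumerate}[label=(\roman*)]
\item Suppose that $A$ has independent centered entries bounded by $b$, and that the variances in each row and each column sum to at most $S$. Then $\|A\|^2\lesssim S+b^2$ overwhelmingly.
\item If $G$ has $n$ rows and $B$ is fixed, then $\|GB\|\le\|B\|_{\mathrm F}+2\sqrt n\,\|B\|$ with probability at least $1-e^{-n/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a $d_1\times d_2$ matrix, the rectangular Bernstein inequality \cite[Theorem 1.6]{Tro} gives
\[
\Prob(\|A\|\ge t)\le(d_1+d_2)\exp\Big\{-\frac{t^2/2}{S+bt/3}\Big\}.
\]
Taking $t=(\sqrt S+b)\log^2d$ proves (i). For (ii), the Chevet--Gordon inequality gives $\E\|GB\|\le\|B\|_{\mathrm F}+\sqrt n\,\|B\|$. The map $G\mapsto\|GB\|$ is $\|B\|$-Lipschitz, so Gaussian concentration completes the proof \cite{Ver}.
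\end{proof}

\end{document}
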